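\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\hZ}{\tfrac12\mathbb Z}
\newcommand{\bC}{\mathbf C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Def}{Def}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
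\newtheorem{question}[equation]{Question}

\begin{document}

\title[The sharp $L^1$ curvature estimate]{The Sharp $L^1$ Curvature Estimate for Minimal Submanifolds and Stationary Varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the area of a minimal submanifold of a Euclidean ball controls the interior $L^1$-norm of its second fundamental form $A$, in every dimension and codimension. The estimate holds for all stationary integral varifolds, with no assumption on stability, topology or multiplicity. It answers, in the stationary case, a question of Kolasi\'nski and Menne on integral bounds for $A$. Scherk's surfaces show that the exponent $1$ is optimal. We also show that a varifold within distance $h$ of a plane of any multiplicity has total curvature $O(h^\alpha)$ for every $\alpha<1$, and this range is optimal too.
\end{abstract}

\maketitle

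\section{Introduction}

An integral $n$-varifold in an open subset of $\RR^{n+k}$ is stationary if its first variation vanishes. By Allard's theorem \cite{All}, this class is compact under a mass bound, and so it contains all limits of minimal submanifolds of bounded area. A basic problem is to determine how much a mass bound says about curvature.

Menne \cite{Men} proved that an integral varifold with locally bounded first variation has an approximate second fundamental form $A$ almost everywhere. His proof gives no integral estimate. Kolasi\'nski and Menne \cite[Question 2]{KM} asked about the integrability of $A$, and noted that no positive result was known. We consider the stationary case of this problem, in the following quantitative form.

\begin{question}\label{q}
For which $p>0$ does the mass of a stationary integral varifold give an interior bound for $\int|A|^p$?
\end{question}

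Strong estimates are available under additional hypotheses. Schoen--Simon--Yau \cite{SSY} treated stable hypersurfaces. Naber--Valtorta \cite{NV20} proved a weak $L^7$ bound for minimizing hypersurfaces, and Lihn \cite{Li} recently proved an $L^2$ bound for minimizing currents mod $2$. For surfaces, Ilmanen \cite{Il} bounded $\int|A|^2$ in terms of area and genus.

In general the obstacle is a plane of higher multiplicity. The sheets near such a plane can be joined by arbitrarily many necks of unrelated sizes, so there is no $\eps$-regularity theorem. There has been much recent progress on the qualitative theory. Brena--De Lellis--Franceschini \cite{BDF} proved $C^\infty$ rectifiability, and Hirsch--Spolaor \cite{HS} bounded the singular set of two-valued Lipschitz graphs. The preprints \cite{O1,O2} show that the singular set always has measure zero, and in fact dimension at most $n-1$, as conjectured in \cite{BDD}. These theorems do not bound the curvature of the regular part.

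Our first result answers Question \ref{q}.

\begin{theorem}\label{t:main}
Let $V$ be a stationary integral $n$-varifold in $B_2\subset\RR^{n+k}$ with $\|V\|(B_2)\le\Lambda$. Then
\[
\int_{B_1\cap\reg V}|A|\,d\|V\|\le C(n,k,\Lambda).
\]
\end{theorem}

\begin{remark}
No such bound holds for $p>1$. Scherk's singly periodic surface, scaled to have period $s\to0$, has bounded area in $B_2$, while $\int_{B_1}|A|^p\approx s^{1-p}$. Products with $\RR^{n-2}$ give examples for all $n\ge2$.
\end{remark}

\begin{remark}
The theorem applies to properly immersed minimal submanifolds, whose images are regular almost everywhere by analyticity. Taking cones, it also bounds $\int_M|A|$ in terms of volume for closed minimal submanifolds $M$ of a round sphere. By \cite{O1}, the integral in Theorem \ref{t:main} is the integral of Menne's approximate curvature over all of $B_1$. Our proofs do not use \cite{O1,O2}.
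\end{remark}

Our second result says that necks carry little total curvature near a plane, however many there are.

\begin{theorem}\label{t:flat}
Suppose in addition that $\spt V$ lies within distance $h$ of an $n$-plane. Then for every $\alpha\in(0,1)$,
\[
\int_{B_1\cap\reg V}|A|\,d\|V\|\le C(n,k,\Lambda,\alpha)\,h^\alpha .
\]
\end{theorem}

\begin{remark}
This fails for $\alpha=1$. A Scherk surface with small angle $h$ and very small period $s$ has about $1/s$ necks in $B_1$. Each is modelled on a catenoid of size about $hs$, and the catenoid has $\int|A|=\infty$.
\end{remark}

The proof is a covering argument. The method goes back to the quantitative stratification of Cheeger--Naber \cite{CN} and the neck decompositions of Jiang--Naber \cite{JN} and Naber--Valtorta \cite{NV19}. Huang--Jiang \cite{HJ} proved an $L^1$ curvature bound for mean curvature flow in $\RR^3$ by such a covering. They use the value of the density to decide whether the pinched points can spread out, so that only the most symmetric singularity models have to be understood. We use this device with the half-integers as the critical densities. These are the densities of \emph{books}, that is, unions of half-planes with a common boundary.

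In \cite{HJ} the covering ends at flat balls, where multiplicity one gives regularity. For varifolds the flat balls are the main difficulty, and three further ingredients are needed. First, the distance of the density from $\hZ$ is bounded linearly by the density drop. This makes the curvature of the pages of a book summable over all scales. Second, the distance of $V$ from families of ordered affine graphs, summed over one scale, grows by at most a logarithm from one scale to the next. This handles the region where the density is below the multiplicity $Q$ of the plane. Third, a blow-up at the plane may lose energy, but the loss is bounded by the separation of the sheets times a Riesz measure. It therefore disappears in a second blow-up at a typical point of density $Q$, and dimension reduction then produces a book.

\section{Preliminaries}

\subsection{Notation}
We assume $n\ge2$, since $A=0$ when $n=1$. Write $z=(x,y)\in\RR^n\times\RR^k$ and $\pi(z)=x$. We use balls $B_r(p)\subset\RR^{n+k}$, discs $D_r(x)\subset\RR^n$ and cylinders $\bC_r(x)=D_r(x)\times\RR^k$. A ball $B$ has radius $r_B$, and $\pi_L$ is the projection onto a subspace $L$.

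Unless stated otherwise, \emph{varifold} means stationary integral $n$-varifold. Its weight is $\mu$, and integrals over subsets of $\RR^{n+k}$ are taken with respect to $\mu$. Let $P$ be the projection onto the tangent plane, and $\xi^\perp=P^\perp\xi$. We write $\partial$ for Euclidean derivatives, $\Delta_0$ for the Laplacian of $\RR^n$, and
\[
\nabla f=P\partial f,\qquad \Delta f=\tr(P\partial^2f),\qquad \dv X=\tr(P\partial X).
\]
Curvature integrals are taken over the regular set. For $g:\RR^n\to\RR^k$, we compare $A$ and $\partial^2g$ as bilinear maps on $\RR^{n+k}$ by composing them with $P$ and $\pi$. A \emph{piece} of $V$ in an open set $U$ is its restriction to a relatively open and closed subset of $\spt V\cap U$. It is again stationary.

Constants $c,C$, and those implicit in $\ls$, depend only on $n$, $k$ and a fixed upper bound $\Lambda$ for all densities that occur. Further dependence is shown by a subscript.

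\subsection{Monotonicity and density}
Fix a smooth $\phi\ge0$ with $\phi'<0$ on $[0,1)$, $\phi=0$ on $[1,\infty)$ and $\int_{\RR^n}\phi(|x|^2)dx=1$. For any point $p$, with $\phi,\phi'$ evaluated at $|z-p|^2/r^2$, the density and its monotonicity formula are
\begin{equation}\label{e:mono}
\Theta(p,r)=r^{-n}\int\phi,\qquad r\partial_r\Theta=2r^{-n-2}\int|\phi'|\,|(z-p)^\perp|^2 .
\end{equation}
Hence $\Theta(p,r)\ge1$ for $p\in\spt V$, and
\begin{equation}\label{e:drop}
r^{-n-2}\int_{B_r(p)}|(z-p)^\perp|^2\ls\Theta(p,2r)-\Theta(p,r).
\end{equation}
We say $V$ has \emph{density at most $\lambda$ in $U$} if $\Theta(p,r)\le\lambda$ whenever $B_r(p)\subset U$. Put $\Gamma=100n$ and
\[
m(B)=\max_{p\in\overline{2B}}\Theta(p,\Gamma r_B).
\]
Then $V$ has density at most $m(B)$ in $2B$. Let $G(\lambda)\in[0,\infty]$ be the supremum of $\int_{B_1}|A|$ over all varifolds of density at most $\lambda$ in $B_2$.

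We use the following standard facts \cite{All,Si83}.
\begin{enumerate}
\item[(F1)] Integral varifolds with locally bounded mass and first variation subconverge to an integral varifold. For stationary ones the supports also converge. A stationary integral varifold with constant tangent plane is locally a sum of parallel planes with integer multiplicities.
\item[(F2)] For Lipschitz $f$, the restrictions $V_t$ of $V$ to $\{f>t\}$ satisfy $\int\|\delta V_t\|(U)\,dt\le\int_U|\nabla f|$.
\item[(F3)] Any compactly supported integral varifold $W$ has $(\text{mass})^{(n-1)/n}\ls\|\delta W\|$. On a stationary one, $\|f\|_{n/(n-1)}\ls\|\nabla f\|_1$ for compactly supported $f$.
\item[(F4)] If $f\ge0$ and $\Delta f\ge-a$, then $f(p)\ls r^{-n}\int_{B_r(p)}f+ar^2$ for $p\in\spt V$.
\end{enumerate}
Let $f=y-g(x)$, where $\Delta_0g=0$, $|\partial g|\le\xi$, $|\partial^2g|\le\kappa$ and $\kappa|f|\le c$. Since $\tr(\pi P^\perp)=|\nabla y|^2$, we have $|\Delta f|\ls\kappa|\nabla y|^2$. Thus $\Delta|f|^2\ge|\nabla f|^2-C\kappa\xi^2|f|$. If $\mu(\bC_{2r})\ls r^n$, then (F4), the usual interpolation and a cutoff give
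\begin{equation}\label{e:sup}
\sup_{\spt V\cap\bC_r}|f|+\Big(r^{2-n}\int_{\bC_r}|\nabla f|^2\Big)^{1/2}\ls r^{-n}\int_{\bC_{2r}}|f|+\kappa\xi^2r^2 .
\end{equation}

Heights are measured by the seminorms
\[
\|e\|_{p,R}^2=R^{-n-2}\int\phi(|z-p|^2/R^2)\,(e\cdot(z-p))^2 .
\]

\begin{lemma}\label{l:drift}
Let $R,R'\approx r$ and $|p-p'|\ls r$, and let $U$ be the convex hull of $B_R(p)\cup B_{R'}(p')$. Suppose $\mu(U)\ls r^n$ and $\int_U|(z-p)^\perp|^2+|(z-p')^\perp|^2\le\delta^2r^{n+2}$. Then $\big|\|e\|_{p,R}-\|e\|_{p',R'}\big|\le C\delta$ for unit vectors $e$, where $C$ depends on the comparability constants.
\end{lemma}

\begin{proof}
Take $r=1$ and interpolate $(p_t,R_t)$ linearly. Let $f$ be the integrand of $H(t)=\|e\|^2_{p_t,R_t}$, and put $X=\dot p+(\dot R/R_t)(z-p_t)$. Then $\partial_tf+\partial f\cdot X+n(\dot R/R_t)f=0$. Testing stationarity with $fX$ gives $\dot H=-\int(\partial f)^\perp\cdot X^\perp$. We have $\|X^\perp\|_{L^2(U)}\ls\delta$ and $|(\partial f)^\perp|\ls\phi\,|e\cdot(z-p_t)|+|(z-p_t)^\perp|$. Hence $|\dot H|\ls\delta(H+\delta^2)^{1/2}$, and we integrate.
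\end{proof}

\subsection{Counting sheets}
The next lemma is the counting step in Almgren's Lipschitz approximation \cite{Alm,BDD}. Let $\Pi$ be either $\pi$, or the map $\Pi_L(z)=(\pi_Lz,\dist(z,L))$ on $\{\dist(z,L)>1/4\}$, where $\dim L=n-1$. Both are Riemannian submersions. Let $\tau$ be the distance from $P$ to the projection onto $(\ker d\Pi)^\perp$. Let $M(x)$ count the points of $V$ in $\Pi^{-1}(x)$ with multiplicity.

\begin{lemma}\label{l:count}
Suppose $\mu(\Pi^{-1}D_{2r})\ls r^n$ and $\int_{\Pi^{-1}D_{2r}}\tau^2\le cr^n$, with $r\le c$ if $\Pi=\Pi_L$. Then for some integer $Q$,
\[
\int_{D_r}|M-Q|\,dx\ls\int_{\Pi^{-1}D_{2r}}\tau^4 .
\]
\end{lemma}

\begin{proof}
For small $c$ there is an integer $Q$ such that $\mu(\Pi^{-1}D)/|D|$ is within $1/4$ of $Q$ for all discs $D\subset D_{3r/2}$ of radius at least $r/4$. Indeed, by the lower density bound, the support over $D_{7r/4}$ lies in boundedly many balls of radius $r$. Along a sequence with $c\to0$, each rescaled cluster of these balls converges to parallel planes by (F1).

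Fix $x\in D_r$ and apply this observation successively to the discs $D_\rho(x)$, $\rho=2^{-j}r$. Their mass ratios stay within $1/4$ of $Q$ up to and including the first $\rho$ with $\int_{\Pi^{-1}D_\rho(x)}\tau^4>c'\rho^n$. The Jacobian of $\Pi$ on $V$ lies in $[1-C\tau^2,1]$. So if there is no such $\rho$ and $x$ is a Lebesgue point of $M$, then $M(x)=Q$. If there is one, then $\int_{D_\rho(x)}|M-Q|\ls\rho^n\ls\int_{\Pi^{-1}D_\rho(x)}\tau^4$. Besicovitch's theorem finishes the proof.
\end{proof}

\subsection{Slabs}
Put $\iota=1/(2n+8)$.

\begin{definition}
A \emph{$(\kappa,h)$-slab} is a varifold $V$ of density at most $\Lambda$ in $\bC_8$, together with a harmonic function $g:D_8\to\RR^k$, such that
\[
|g|\le\kappa,\qquad |y-g(x)|\le h\ \text{ on }\spt V,\qquad 0<\kappa^{1+\iota}\le h\le\kappa\le1 .
\]
\end{definition}

A slab has $\int_{\bC_7}|\nabla y|^2\ls\kappa^2$. For small $\kappa$ it is close to $Q$ copies of $D_8$, and we call $Q$ its \emph{multiplicity}. The Jacobian of $\pi$ is $1-\frac12|\nabla y|^2+O(|\nabla y|^4)$. So by Lemma \ref{l:count}, the signed measure $\sigma=\pi_\#\big((1-\frac12|\nabla y|^2)\mu\big)-Q\,dx$ satisfies
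\begin{equation}\label{e:sigma}
|\sigma|(D_r(x))\ls\int_{\bC_{2r}(x)}|\nabla y|^4\qquad\text{if }D_{2r}(x)\subset D_7,\ r\ge\kappa^{1/2}.
\end{equation}

We will prove the following form of Theorem \ref{t:flat}.

\begin{theorem}\label{t:slab}
For $\alpha\in(0,1)$, every $(\kappa,h)$-slab with $\kappa\le c_\alpha$ satisfies $\int_{\bC_1}|A-\partial^2g|\le C_\alpha(h\kappa)^{\alpha/2}$.
\end{theorem}

Slabs arise in two ways. We say $V$ is \emph{$t$-flat on $B$} if $\spt V\cap2B$ lies within $tr_B$ of an $n$-plane. If $t\le c$, then $\spt V\cap B$ is covered by the unit cylinders of $C$ rescaled $(Ct,Ct)$-slabs with $g=0$, of scale $r_B/100$. The second way is the following.

\begin{lemma}\label{l:recenter}
Let $W$ be a piece of a slab in $\bC_{20r}(x_0)$, with $x_0\in D_2$ and $r\le1/10$. Suppose $|y-g-\ell|\le sr$ on $\spt W$, where $\ell$ is affine, and that $s$ and $\xi=\kappa+|\partial\ell|$ are small. After a rigid motion and a dilation by $1/(2r)$, $W$ restricts to a $(\kappa',h')$-slab with
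\[
h'=C\big(s+\kappa\xi r+(\kappa r)^{1+\iota}\big),\qquad \kappa'=h'+C\kappa r .
\]
Its unit cylinder contains $\spt W\cap\bC_r(x_0)$. In the original coordinates, the Hessian of its harmonic function differs from $\partial^2g$ by $O(h'/r)$.
\end{lemma}

\begin{proof}
Translate and dilate, and write $g+\ell=\ell_0+g'$, where $\ell_0$ is the first-order Taylor polynomial. Then $|\partial\ell_0|\ls\xi$ and $\|g'\|_{C^3(D_9)}\ls\kappa r$. Move the graph of $\ell_0$ to $\RR^n$ by a translation and a rotation of angle $O(\xi)$. This changes $x$ by $O(\xi)$ on the support. In the new coordinates $|y-g'(x)|\ls s+\kappa\xi r$, and the Hessian changes by $O(\kappa\xi r)$. The last term in $h'$ ensures $\kappa'^{1+\iota}\le h'$.
\end{proof}

\section{Density and Splitting}

In this section we show that pinched points can spread in $n-1$ directions only at half-integer densities. For an $(n-1)$-dimensional subspace $L$, set
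\[
E(p,L,r)=r^{-n-2}\int_{B_{20nr}(p)}|(z-p)^\perp|^2+r^2|P^\perp\pi_L|^2 .
\]
From now on $\gamma\le10^{-4}\Gamma^{-1}$ is a ratio of scales, with $1/\gamma$ an integer.

\begin{proposition}\label{p:quant}
Suppose $\mu(B_{20nr}(p))\ls r^n$, and write $E=E(p,L,r)$.
\begin{enumerate}
\item $\dist(\Theta(p,r),\hZ)\ls E$. Only the part of $E$ in $B_{10r}(p)$ is needed.
\item Let $E\le t^2\le c_\gamma$. Let $B$ have radius $\gamma r$, with $2B\subset B_{19nr}(p)$ and $4B\cap(p+L)=\emptyset$. Then in $2B$, $V$ is a sum of at most $C_\gamma$ pieces, each $C_\gamma t^{1/n}$-flat on $B$.
\end{enumerate}
\end{proposition}

The vector field used for (1) comes from Simon \cite{Si93}. Part (2) is an angular form of Almgren's height bound; compare \cite{BDD}.

\begin{proof}
Take $p=0$ and $r=1$. Write $z=(\zeta,z')\in L\times L^\perp$ and $s=|z'|$. Then $\int|z'^\perp|^2\ls E$. Where $s$ is bounded below, the tilt $\tau$ for $\Pi_L$ therefore has $\int\tau^2\ls E$.

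(1) We may assume $E$ is small. If $\psi(\zeta,s)$ is smooth and even in $s$, then
\[
\dv(\psi z')=\partial_s(s\psi)+\psi|P^\perp\pi_L|^2-(\partial\psi)^\perp\cdot z'^\perp .
\]
So $\int\partial_s(s\psi)\,d\mu=O(E)$ if $\psi$ is supported in $B_2$. Let $\phi_0=\phi(|\zeta|^2+s^2)$. Let $\phi_1=\chi(s)\int_0^\infty\phi_0\,ds$, where $\chi\in C_c^\infty(\frac12,1)$ has integral one. The choice $\psi=s^{-1}\int_0^s(\phi_0-\phi_1)$ gives $\Theta(0,1)=\int\phi_1\,d\mu+O(E)$. Apply Lemma \ref{l:count} on small overlapping discs covering $\spt\phi_1$. They all give the same integer $j$, and
\[
\int\phi_1\,d\mu=j\iint\phi_1\,d\zeta\,ds+O(E)=\tfrac j2+O(E).
\]

(2) Let $\delta=C_\gamma t^{1/n}$. Let $p_0\in\spt V\cap B_{19n}$ have $s(p_0)\ge2\gamma$. Let $f$ be a cutoff function of the direction $z'/s$, equal to $1$ within $\delta$ of the direction of $p_0$ and to $0$ beyond $2\delta$. Then $\int_{B_\gamma(p_0)}|\nabla f|\ls_\gamma t/\delta$. The proof of the monotonicity formula gives
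\[
\frac d{d\rho}\Big(\rho^{-n}\int_{B_\rho(p_0)}f\Big)\ge-\rho^{-n}\int_{B_\rho(p_0)}|\nabla f| .
\]
Integrate from $c\gamma\delta$ to $\gamma$. The loss is $\ls_\gamma t\delta^{-n}$, which is small, so $\int_{B_\gamma(p_0)}f\ge c\gamma^n$. Thus there are at most $C_\gamma$ such points with $4\delta$-separated directions. The directions of $\spt V\cap2B$ therefore lie in $C_\gamma$ closed caps of radius $4\delta$. The components of the union of the caps give the pieces.
\end{proof}

A set \emph{spans at scale $r$} if it is not contained in the $\gamma r$-neighborhood of any affine $(n-2)$-plane. It then contains \emph{spanning points} $p_0,\dots,p_{n-1}$, each at distance at least $\gamma r$ from the affine hull of the preceding ones.

\begin{lemma}[Cone splitting]\label{l:split}
Let $X$ span at scale $r$, with $\diam X\le8nr$ and $m-a\le\Theta(p,r)\le\Theta(p,\Gamma r)\le m$ for all $p\in X$. Let $p_0+L$ be the affine hull of spanning points. Then
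\[
E(p_0,L,r)+\dist(m,\hZ)\le C_\gamma a .
\]
\end{lemma}

\begin{proof}
By \eqref{e:drop}, $\int_{B_{20nr}(p_0)}|(z-p_i)^\perp|^2\ls ar^{n+2}$. Subtracting controls $(p_i-p_0)^\perp$, and hence $E$. Now apply Proposition \ref{p:quant}(1).
\end{proof}

Between consecutive half-integers this gives a polynomial bound.

\begin{lemma}\label{l:descent}
Let $\lambda\in\hZ$ and suppose $G(\lambda-\frac12+d_0)<\infty$ for some $d_0\in(0,\frac14)$. There is $C_1$, depending also on $d_0$ and this value of $G$, such that if $V$ has density at most $\lambda-d$ in $B_2$, with $0<d<\frac14$, then
\[
\int_{B_1}|A|\le d^{-C_1},\qquad\int_{B_1\cap\{\Theta(\cdot,r)\ge\lambda-1/4\}}(1+|A|)\le d^{-C_1}r^{1/2}\quad(r\le1).
\]
\end{lemma}

\begin{proof}
Cover $B_1$ by balls of radius $1/(4\Gamma)$. Whenever $m(B)>\lambda-\frac12+d_0$, cover $B$ by children of radius $\gamma r_B$ with $\gamma r_B$-separated centers in $B$. The function $m$ does not increase from parent to child.

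Divide $(\lambda-\frac12+d_0,\lambda-d]$ into $O(\log(1/d))$ intervals, each shorter than $c_\gamma$ times its distance from $\hZ$. Consider the children $B'$ of $B$ for which $m(B')$ lies in the same interval as $m(B)$. By Lemma \ref{l:split}, the points realizing these $m(B')$ do not span. So there are at most $C\gamma^{2-n}$ such children, and they satisfy $\sum r_{B'}^{n-3/2}\le\frac12r_B^{n-3/2}$ once $\gamma$ is fixed small.

Each change of interval costs a bounded factor. Hence $\sum r_B^{n-3/2}\le d^{-C}$ over the whole tree, and the leaves cover almost all of $V$ in $B_1$. On a leaf, $\int_B(1+|A|)\le Cr_B^{n-1}$. Finally, a leaf that meets $\{\Theta(\cdot,r)\ge\lambda-\frac14\}$ has $r_B<r$.
\end{proof}

\section{Book Regions and Content Estimates}

We next cover a ball that is not flat and whose density is almost a half-integer. It is important that the constants do not depend on the angle $\theta$.

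\begin{theorem}[Covering of book regions]\label{t:book}
For every $\eta>0$ there is $\eps=\eps_\eta>0$ with the following property. Let $\lambda\in\hZ$ and $0<\theta\le\min(1,\bar\theta)$. Let $V$ be a varifold in $B_{2\Gamma}$ lying within $\bar\theta$ of an $n$-plane, and suppose
\[
m(B_1)\le\lambda+\eps\theta^2,\qquad\int_{B_3}\dist(z,S)^2\ge\theta^2\quad\text{for all affine $n$-planes }S.
\]
Then $\reg V\cap B_1$ is covered by two countable families $\cR,\cD$ of balls, centered in $B_1$ and of radius at most $1/2$, such that:
\begin{enumerate}
\item $\sum_{\cR}r_B^{n-1}\le\eta$, and $V$ is $C\bar\theta$-flat on each $B\in\cR$.
\item For $B\in\cD$, $V$ is $C_\eta\bar\theta$-flat on $B$ and has density at most $\lambda-\eps\theta^2$ in $2B$.
\item Each $B\in\cD$ carries a number $t_B\in[0,1]$, and $\sum_{t/2<t_B\le t}r_B^{n-1}\le C_\eta$ for all $t>0$. If $t_B\le t\le c_\eta\theta$, then in $2B$, $V$ is a sum of at most $C_\eta$ pieces, each $C_\eta t^{1/n}$-flat on $B$.
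\end{enumerate}
\end{theorem}

\begin{proof}
We choose $\gamma$ small in terms of $\eta$, and then $\eps$. Put $\omega=\eps\theta^2$ and
\[
\cP_j=\{p\in\bar B_2:\Theta(p,\Gamma\gamma^j)\ge\lambda-\omega\}.
\]
These compact sets decrease with $j$. Let $e$ be a unit normal to the given plane. Since $e\cdot(z-p)=e\cdot(z-p)^\perp+Pe\cdot(z-p)$, inequality \eqref{e:drop} and the Caccioppoli inequality give
\begin{equation}\label{e:top}
\|e\|_{p,10}\ls\bar\theta\qquad(p\in\cP_1).
\end{equation}

Suppose $\cP_1$ does not span at scale $1$. Cover $B_1$ by balls of radius $\gamma$ with $\gamma$-separated centers. Put a ball in $\cR$ if its center is within $4\gamma$ of $\cP_1$, and otherwise in $\cD$ with $t_B=1$. Then $\sum_\cR r_B^{n-1}\ls\gamma$. The flatness in (1) follows from \eqref{e:top}, Lemma \ref{l:drift} and (F4). So assume $\cP_1$ spans, and let $L$ be the direction of the hull of a set of spanning points.

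\emph{Step 1: Construction.} Let $I_0\subset L$ be a closed cube of side $4$ containing $\pi_L\bar B_2$. Subdivide it repeatedly with ratio $\gamma$. For a cube $I$ of generation $j$, set $r_I=\gamma^j$ and
\[
\cP_I=\cP_j\cap\pi_L^{-1}I,\qquad m(I)=\max\{\Theta(p,\Gamma r_I):p\in\bar B_2\cap\pi_L^{-1}I\}.
\]
Call $I$ \emph{pinched} if $\cP_I\ne\emptyset$. In that case let $p_I\in\cP_I$ realize $m(I)$. Put $\delta(I_0)=\sqrt\eps$, and for the other pinched cubes put
\[
\delta(I)=\theta^{-1}\max\{|m(J)-\lambda|^{1/2}:J=I\text{ or $J$ is a pinched child of }I\}\le\sqrt\eps .
\]
We declare $I_0$ a \emph{book cube}, with the spanning points already chosen. The \emph{candidates} are $I_0$ and the pinched children of book cubes. A candidate $I\ne I_0$ is a book cube if the points $p_J$ of its pinched children span at scale $r_I$ and
\begin{equation}\label{e:stop}
\sum_{J\supset I}\delta(J)\le\eps^{1/4}.
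\end{equation}
Otherwise it is \emph{terminal}, and its pinched children are \emph{restart cubes}. For a book cube $I$, let $p_0^I+L_I$ be the hull of its spanning points, and put $\|e\|_I=\|e\|_{p_0^I,10r_I}$.

\emph{Step 2: Geometry of book cubes.} We prove by induction on the generation that each book cube $I$ has the following properties.
\begin{enumerate}
\item[(a)] $E(p_0^I,L_I,r_I)\le C_\gamma\theta^2\delta(I)^2$.
\item[(b)] $\big|\|e\|_I-\|e\|_{I_0}\big|\le C_\gamma\theta\sum_{J\supset I}\delta(J)$ for all unit $e$, and the angle between $L_I$ and $L$ is at most $C_\gamma\sum_{J\supset I}\delta(J)$.
\item[(c)] If $p\in\cP_I$ and $\Theta(p,\Gamma r_I)-\Theta(p,\Gamma r_I/2)\le a^2\theta^2$, then $\dist(p,p_0^I+L_I)\le C_\gamma(a+\delta(I))r_I$.
\item[(d)] $\diam\cP_J\le8nr_J$ for all children and grandchildren $J$ of $I$.
\end{enumerate}
Property (a) follows from Lemma \ref{l:split} and (d) for the parent $\hat I$. At the scale of $\hat I$, the spanning points of $I$ have density drop at most $\theta^2(\delta(\hat I)^2+\delta(I)^2)$. So Lemma \ref{l:drift} and (c) for $\hat I$ give (b).

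For (c), write the distance as $tr_I$, and let $S$ be the span of $L_I$ and $p-p_0^I$. By (a) and \eqref{e:drop}, the mean square of $|P-\pi_S|$ on $B_{10r_I}(p_0^I)$ is $\ls_\gamma\theta^2(a+\delta(I))^2t^{-2}$. On that ball,
\[
|\pi_{S^\perp}(z-p_0^I)|\le|(z-p_0^I)^\perp|+10r_I|P-\pi_S| .
\]
So $\|e\|_I\ls_\gamma\theta(a+\delta(I))/t$ for all unit $e\perp S$. By hypothesis, some such $e$ has $\|e\|_{I_0}\ge c\theta$. Then $\|e\|_I\ge c\theta/2$ by (b) and \eqref{e:stop}. This proves (c).

For (d), property (c) puts $\cP_J$ within $C_\gamma\sqrt\eps\,r_I$ of a plane almost parallel to $L$, and $\pi_L\cP_J\subset J$.

Now let $J\ne I_0$ be a candidate or a restart cube. Apply Lemma \ref{l:drift} between $J$ and its nearest book ancestor, and use (b) and \eqref{e:top}. This gives $\|e\|_{p_J,\Gamma r_J}\ls\bar\theta$ for unit normals $e$ of the given plane. By (F4),
\begin{equation}\label{e:Jflat}
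\spt V\cap B_{\Gamma r_J/2}(p_J)\ \text{ lies within $C\bar\theta r_J$ of an $n$-plane.}
\end{equation}

\emph{Step 3: Content estimates.} Summing over candidates and restart cubes, we claim that
\begin{equation}\label{e:window}
\sum_{t/2<|m(I)-\lambda|\le t}r_I^{n-1}\le C_\gamma\qquad\text{for all }t>0.
\end{equation}
Divide this range of values of $m$ into $C_\gamma$ intervals of length $c_\gamma t$, and fix one. The maximal cubes with $m(I)$ in the interval have disjoint interiors, so they contribute at most $1$. By Lemma \ref{l:split}, the points $p_J$ of the children that stay in the interval do not span. There are at most $C\gamma^{2-n}$ such children, so each further generation contributes at most half as much as the one before. This proves \eqref{e:window}.

Summing \eqref{e:window} over dyadic $t\le2\omega$ gives $\sum\delta(I)r_I^{n-1}\le C_\gamma\sqrt\eps$ over all candidates. Terminal cubes have disjoint interiors. Hence those that violate \eqref{e:stop} have $\sum r_I^{n-1}\le C_\gamma\eps^{1/4}$. Each of the others has at most $C\gamma^{2-n}$ pinched children. So the restart cubes satisfy
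\begin{equation}\label{e:restart}
\sum r_J^{n-1}\le C\gamma+C_\gamma\eps^{1/4}.
\end{equation}

\emph{Step 4: The covering.} Let $U_I$ be the set of points of $B_1$ within $4r_I$ of $\cP_I$, with $U_{I_0}=B_1$. For each restart cube $J$, cover $U_J$ by $C$ balls of radius $r_J$ centered in $U_J$, and put them in $\cR$. For each candidate $I$ of generation $j$, cover
\[
\{z\in U_I:\dist(z,\cP_{j+1})>4\gamma^{j+1}\}
\]
by $C_\gamma$ balls of radius $\gamma^{j+1}$ centered in this set, and put them in $\cD$. Set $t_B=\theta\delta(I)$ if $I$ is a book cube, and $t_B=1$ otherwise.

Let $z\in\reg V\cap B_1$. Let $j\in[0,\infty]$ be the supremum of the $i\ge1$ with $\dist(z,\cP_i)\le4\gamma^i$. If there is none, then $z$ is covered at $I_0$. Otherwise let $p$ be a nearest point of $\cP_j$, or $p=z$ if $j=\infty$. Follow nested cubes containing $\pi_Lp$. They are pinched up to generation $j$. If the chain reaches a terminal cube before generation $j$, then $z$ is covered by $\cR$. If it does not and $j<\infty$, then $z$ is covered by $\cD$. In the remaining case all the cubes are book cubes. Then (b) shows that $V$ stays away from planes at arbitrarily small scales around $z$, which contradicts regularity.

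Assertions (1), (2) and the sum in (3) follow from the construction and \eqref{e:Jflat}--\eqref{e:restart}. Finally suppose $t_B\le c_\eta\theta$, and suppose that $4B$ contains a point $p\in p_0^I+L_I$. Move the center and radius continuously from $(p_0^I,r_I)$ to $(p,\Gamma r_B)$. By (a) and Proposition \ref{p:quant}(1), the density stays within $C_\gamma t_B^2<\omega$ of $\hZ$, and hence of $\lambda$. So $p\in\cP_{j+1}$, where $r_B=\gamma^{j+1}$. This contradicts the choice of $B$. Proposition \ref{p:quant}(2) now completes (3).
\end{proof}

\section{Ordered Sheets}

Near a plane we study one normal coordinate at a time and order its values. The proof of the first lemma uses the Kiselman-type minimum principle of Ross--Witt Nystr\"om \cite{RWN}.

\begin{lemma}\label{l:sheets}
Let $V_j$ be varifolds in $D\times\RR^k$ with $\sup|y|\to0$, converging to $Q$ copies of the disc $D$. Let $f_j\in C^2$ have $\sup_{\spt V_j}|f_j|$ and $\int|\nabla f_j|$ bounded, and suppose $\pi_\#(|\Delta f_j|\mu_j)\rightharpoonup\nu$. Then along a subsequence there are bounded functions $u_1\ge\dots\ge u_Q$ such that
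\[
\int F(x,f_j)\,d\mu_j\to\sum_i\int F(x,u_i)\,dx\qquad\text{for }F\in C_c(D\times\RR).
\]
The partial sums $U_i=u_1+\dots+u_i$ satisfy $\Delta_0U_i\ge-\nu$, and $|\Delta_0U_Q|\le\nu$.
\end{lemma}

\begin{proof}
The measures $(x,f_j)_\#\mu_j$ subconverge to $dx\otimes\varrho_x$, where $\varrho_x$ has mass $Q$. By (F2) and Fatou's lemma, for almost every $t$ the restrictions to $\{f_j>t\}$ have bounded first variation along a subsequence. By (F1), $\varrho_x(t,\infty)$ is an integer for almost every $x$. Thus $\varrho_x=\sum\delta_{u_i(x)}$.

For $\psi\in C_c^\infty(D)$ we have $\Delta\psi-\Delta_0\psi\to0$ in $L^1(\mu_j)$. This gives $|\Delta_0U_Q|\le\nu$. For affine $\ell$ we have $\Delta(f_j-\ell)_+\ge-|\Delta f_j|$ weakly. So $\Psi(x,t)=\sum_i(u_i(x)-t)_+$ satisfies $\Delta_0[\Psi(x,\ell(x))]\ge-\nu$. The same holds for the mollifications $\Psi_\epsilon$ and $\nu_\epsilon$.

The function $U^\epsilon(x)=\min_t(\Psi_\epsilon(x,t)+it+\epsilon t^2)$ is smooth and has a smooth minimizer $t(x)$. Replacing $t(x)$ by its affine approximation at $x_0$ changes the value by $O(|x-x_0|^4)$. Hence $\Delta_0U^\epsilon\ge-\nu_\epsilon$. Finally $U^\epsilon\to\min_t(\Psi+it)=U_i$ in $L^1_{loc}$.
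\end{proof}

Fix an integer $Q$ and put $q=1+1/n$. For a varifold $W$ in $\bC_r(x)$ and a scalar function $v$, define
\begin{align*}
b(W,D_r(x))&=r^{-1}\inf_\cL\Big(r^{-n}\int_{\bC_r(x)}\dist(v,\cL)^q\Big)^{1/q}+r^{1-n}\int_{\bC_r(x)}|\Delta v|,\\
s(W,D_r(x))&=r^{-n-1}\inf_{\ell\text{ affine}}\int_{\bC_{r/100}(x)}|v-\ell| .
\end{align*}
Here $\cL$ runs over families of at most $Q$ affine functions of $x$, of slope at most $1$, which are totally ordered on $D_r(x)$, and $\dist(v,\cL)=\min_{\ell\in\cL}|v-\ell|$. The \emph{core} of $D_r(x)$ is $D_{10^{-4}r}(x)$. Its \emph{children} are the discs of radius $\gamma r$ centered on a maximal $10^{-4}\gamma r$-separated subset of the core. They have bounded overlap, and their cores cover the core of the parent.

\begin{proposition}\label{p:flux}
For each small $\gamma$ there is $\epsilon>0$ with the following property. Let $W\ne0$ be a varifold in $\bC_1$ of mass $\ls1$ and multiplicity at most $Q$. Let $v\in C^2$ have $|\partial v|\le2$. Suppose $|y|,|v|\le\epsilon$ on $\spt W$, and $b(W,D_1)<\beta\le\epsilon$. Then:
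\begin{enumerate}
\item $\sum_{D'}b(W,D')\gamma^{n-1}\ls\beta\log(1/\gamma)$, where $D'$ runs over the children of $D_1$.
\item If $s(W,D_1)\ge\beta/\epsilon$, then $s(W,D')\ge\gamma^{-1/2}s(W,D_1)$ for every child $D'$.
\item In $\bC_{1/20}$, $W$ is a sum of at most $Q$ pieces, on each of which $v$ is within $C\beta^{1/(n+1)}$ of an affine function of slope at most $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\cL$ with $\|\dist(v,\cL)\|_q\le\beta$. A nonnegative affine function on $D_1$ stays within $5\%$ of its central value on $D_{1/20}$. By the lower density bound, $\dist(v,\cL)\le t:=C\beta^{1/(n+1)}$ on $\spt W\cap\bC_{1/2}$. Cutting at the gaps of $\cL$ that exceed $4t$ at the origin proves (3).

For (1) and (2), take any sequence of examples with $\epsilon\to0$. It suffices to prove both statements along a subsequence, with constants independent of the sequence. We omit the index, and divide $v$ and $\cL$ by $\beta$.

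After discarding members of $\cL$, we may assume that it consists of $\ell_1<\dots<\ell_m$, with gaps $g_a=(\ell_{a+1}-\ell_a)(0)\ge1$ and $\|\dist(v,\cL)\|_q\ls1$. Put $g_0=g_m=\infty$, $v_a=v-\ell_a$ and $J_a=[-0.8g_{a-1},0.7g_a]$. Over $D_{1/20}$ we have $|v_a|\ls\dist(v,\cL)$ wherever $-0.8g_{a-1}\le v_a\le0.8g_a$. Also $|\partial(\ell_{a+1}-\ell_a)|\le g_a$.

\emph{Step 1: Energy estimate.} We use truncations as in Boccardo--Gallou\"et \cite{BG}. Let $\psi\in C_c^\infty(D_{1/20})$ equal $1$ on $D_{1/25}$. We claim that for every bounded $\varrho\ge0$ supported in $J_a$ with $\int\varrho\le1$,
\begin{equation}\label{e:energy}
\int\psi^2\varrho(v_a)|\nabla v_a|^2\ls1 .
\end{equation}
We use downward induction on $a$. Let $\chi$ be the continuous function that vanishes to the left of $J_a$, has $\chi'=\varrho+(1+|t|)^{-q}$ on $J_a$, is affine on $[0.7g_a,0.8g_a]$, and vanishes afterwards. Then $0\le\chi\ls1$, and
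\[
\int\psi^2\chi'(v_a)|\nabla v_a|^2=-\int\chi(v_a)\big(2\psi\nabla\psi\cdot\nabla v_a+\psi^2\Delta v\big).
\]
The set $T=\{0.7g_a\le v_a\le0.8g_a\}\cap\bC_{1/20}$ has measure $\ls g_a^{-q}$. On it $-0.35g_a\le v_{a+1}\le-0.15g_a$. The claim for $a+1$ therefore gives $g_a^{-1}\int_T\psi^2|\nabla v_a|^2\ls1+g_a^{1-q}$. This bounds the contribution of $T$ to both sides. On $\{v_a\in J_a\}$, Young's inequality bounds the cross term by $\frac12\psi^2(1+|v_a|)^{-q}|\nabla v_a|^2+C(1+|v_a|)^q$. This proves \eqref{e:energy}.

By \eqref{e:energy} and the Cauchy--Schwarz inequality,
\begin{equation}\label{e:W11}
\int_{\bC_{1/25}\cap\{v_a\in J_a\}}|\nabla v_a|\ls1 .
\end{equation}
For $t\ge1$, the part of $\bC_{1/25}\cap\{v_a\in J_a\}$ where $|v_a|\approx t$ has energy $\ls t$ and measure $\ls t^{-q}$. Apply (F3) to a bump function of $v_a/t$ times a cutoff in $x$. We obtain
\[
\mu\big(\bC_{1/30}\cap\{t\le|v_a|\le2t,\ -0.6g_{a-1}\le v_a\le0.6g_a\}\big)\ls t^{-\frac{(1+q)n}{2(n-1)}}.
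\]
The exponent exceeds $q$. So $\dist(v,\cL)^q$ is uniformly integrable on $\bC_{1/30}$.

\emph{Step 2: Blocks.} Along a subsequence, each $\ell_{a+1}-\ell_a$ either converges or has $g_a\to\infty$. The divergent gaps divide $\cL$ into \emph{blocks}. Let $\chi_a$ be the function of $v_a$ that rises linearly from $0$ to $1$ on $[0.4g_a,0.6g_a]$ and is constant on either side. Let $n_a(x)\,dx$ be the weak limit of $\pi_\#(\chi_a\mu)$. Stationarity and \eqref{e:W11} give
\begin{equation}\label{e:BV}
|\partial n_a|(D_{1/25})\ls\lim g_a^{-1}.
\end{equation}
In particular $n_a$ is constant for a divergent gap. So in the limit each block carries a constant multiple of Lebesgue measure. Call the block \emph{empty} if this multiple is zero, and \emph{occupied} otherwise.

We show that empty blocks can be discarded. Given one, take on each side the largest gap between it and the nearest occupied block, or $\infty$ if there is no such block. Let $g\to\infty$ be the smaller of the two. The empty block is within $Cg$ of an occupied one. By (F2) and \eqref{e:W11}, we can cut $W$ in both gaps, at levels where $0<\chi_a<1$, so that the part between the cuts has first variation $\ls1/g$ in $\bC_{1/25}$. Its mass $M(\rho)$ in $\bC_\rho$ tends to zero. By (F3),
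\[
M(\rho)^{(n-1)/n}\ls g^{-1}+M'(\rho).
\]
If $M(1/30)^{(n-1)/n}$ were much larger than $1/g$, we would have $(M^{1/n})'\ge c$ on $(1/30,1/26)$, which is impossible. So $M(1/30)\ls g^{-n/(n-1)}=o(g^{-q})$. Hence the $q$-th power of the distance from $v$ to the occupied blocks is uniformly integrable on $\bC_{1/30}$.

This already gives (2). If $s(W,D_1)/\beta\to\infty$, there are at least two occupied blocks. Let $g$ be the distance between the extreme ones at the origin. Then $s(W,D_1)\ls g\beta$. Both blocks are equidistributed over every child $D'$, so $s(W,D')\ge cg\beta/\gamma$.

\emph{Step 3: The limit sheets.} Fix an occupied block, and subtract its first member from $v$ and $\cL$. Apply Lemma \ref{l:sheets} on $D_{1/30}$ to a smooth truncation of $v$ at height $\pm K$. Use \eqref{e:energy} for the first and last members of the block. It shows that the measure $\nu$ in that lemma has mass $\ls1$ for all large $K$. The other blocks contribute only constant sheets. Let $K\to\infty$. The part of $W$ near the block then converges to ordered sheets $u_i\in L^q(D_{1/30})$, whose partial sums have $\Delta_0U_i\ge-\nu$ for a measure $\nu$ of mass $\ls1$.

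Consider a gap $g_a$ inside the block. Outside a set of measure $\ls1/g_a$, the function $n_a$ is an integer and counts the sheets above the gap. By \eqref{e:BV} and the Poincar\'e inequality, it equals one fixed integer outside a set of measure $\ls1/g_a$. So each $u_i$ stays on one side of the gap outside such a set. Summing over the gaps, each $u_i$ is within $L^1$-distance $C$ of a single affine function. Together with $\Delta_0U_i\ge-\nu$, this gives $|\Delta_0u_i|(D_{1/40})\ls1$.

On $D_{1/50}$, $u_i$ is therefore the Newtonian potential of a measure of mass $\ls1$, plus a function with Hessian $\ls1$. For a child $D'$, consider
\[
\gamma^{n-2}\inf_{\ell\text{ affine}}\Big(\fint_{2D'}|u_i-\ell|^q\,dx\Big)^{1/q}.
\]
Since $q(n-2)<n$, a unit mass at distance $d$ from $D'$ contributes $\ls\gamma^n(\gamma+d)^{-n}$. The smooth part contributes $\ls\gamma^n$. By Minkowski's inequality, the sum over the children is $\ls\log(1/\gamma)$.

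It remains to order the minimizing functions $\ell_i'$. Since $u_{i+1}\le u_i$, we have
\[
\sup_{D'}(\ell'_{i+1}-\ell'_i)_+\ls\fint_{2D'}(\ell'_{i+1}-\ell'_i)_+\le\fint_{2D'}|u_i-\ell_i'|+|u_{i+1}-\ell'_{i+1}| .
\]
So shifts by constants of this size order them on $D'$. Functions from different blocks are eventually ordered. In the original normalization all their slopes tend to zero, because $|v|\le\epsilon$ and occupied blocks are equidistributed. There are at most $Q$ of them. So they form an admissible family on $D'$, and the uniform integrability from Step 2 gives (1).
\end{proof}

\section{Main Covering Theorems}

In this section we cover a slab. For $\lambda\in\hZ$, let $(S_\lambda)$ be the following statement:
\[
G(\lambda+d)<\infty\text{ for some }d>0,\text{ and Theorem \ref{t:slab} holds for multiplicity at most }\lambda.
\]
Fix an integer $Q\ge1$. For a $(\kappa,h)$-slab put $\rho=\kappa^{2\iota}$, and define the \emph{deficient set}
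\[
\Def=\{z\in\spt V\cap\bC_1:\Theta(p,\rho)\le Q-h^3\text{ for all }p\in B_\rho(z)\}.
\]
The first theorem estimates the curvature on this set. The second covers its complement.

\begin{theorem}[The deficient set]\label{t:def}
Assume $(S_{Q-1/2})$, and let $\alpha\in(0,1)$. If $\kappa$ is small enough, every $(\kappa,h)$-slab of multiplicity at most $Q$ has $\int_{\Def}|A-\partial^2g|\le(h\kappa)^{\alpha/2}$.
\end{theorem}

\begin{theorem}[Covering of a slab]\label{t:cover}
For every $\eta>0$ there is $c_0>0$ with the following property. Let $V$ be a $(\kappa,h)$-slab of multiplicity $Q$ with $\kappa\le c_0$. After changing $g$ by a harmonic function of size $O(h)$ on $D_4$, the set $\spt V\cap\bC_1$ is covered by $\Def$ and finitely many sets of two kinds, with radii $r_i\le1/10$:
\begin{enumerate}
\item Cylinders $\bC_{r_i}(x_i)$ on which Lemma \ref{l:recenter} gives $(\kappa_i,h_i)$-slabs, with
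\[
h_i\ge c_0h,\qquad\kappa_i\ge c_0\kappa,\qquad\sum(h_i\kappa_i)^{1/2}r_i^{n-1}\le\eta(h\kappa)^{1/2}.
\]
\item Balls $B_{r_i}(p_i)$, which occur only if $h\ge c_0\kappa$. After rescaling they satisfy the hypotheses of Theorem \ref{t:book} with $\lambda=Q$ and $\eps=\eps_\eta$, and
\[
c_0\kappa\le\theta_i\le\bar\theta_i\le\kappa/c_0,\qquad\sum\bar\theta_ir_i^{n-1}\ls h .
\]
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:def}]
Let $C_1$ be given by Lemma \ref{l:descent} for $\lambda=Q$, and put $K=6C_1+2(n+k)+4$. We choose $\delta$ small in terms of $\alpha$ and $K$. We then choose $\gamma$ with $C\log(1/\gamma)\le\gamma^{-\delta}$, take $\epsilon$ from Proposition \ref{p:flux}, and finally take $\kappa$ small.

Let $v=y-g(x)$. A \emph{node} is a pair $(W,D)$, where $D$ is a disc of radius $r=\gamma^j$ and $W\neq0$ is a piece of $V$ over $D$. Let $b$ be the sum and $s$ the maximum of the quantities of Section 5 over the components of $v$, and put $\beta=b+hr$. Start with $V$ over $C$ unit discs whose cores cover $D_1$. We stop at a node in the first of the following cases that applies:
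\begin{enumerate}
\item[(a)] $b\ge h^\delta$;
\item[(b)] $W$ has multiplicity less than $Q$, and $s\le\beta/\epsilon$;
\item[(c)] $W$ has multiplicity $Q$, and $r\le h^K$.
\end{enumerate}
Otherwise we split $W$ by Proposition \ref{p:flux}(3) in every component, and restrict the pieces to the children of $D$. The nonzero restrictions are the next nodes.

\emph{The tree is short.} On a node of generation $j$, $v$ is within $C_\gamma h^{\delta/(n+1)}r$ of an affine function of slope at most $C_\gamma jh^{\delta/(n+1)}$. This follows by induction from Proposition \ref{p:flux}(3). Indeed, a nonzero thin piece has multiplicity at least one by (F1), so consecutive slopes differ by at most $C_\gamma h^{\delta/(n+1)}$. Thus Proposition \ref{p:flux} applies at every unstopped node with $j\ls\log(1/h)$.

A child with the same multiplicity as its parent is the whole of $W$ over the smaller disc. An unstopped node of multiplicity less than $Q$ has $s\ge hr$. While the multiplicity stays the same, $s$ grows by $\gamma^{-1/2}$ in each step, and $s\le1$ always. So the process stops, or the multiplicity drops, by the radius $\gamma h^2r^3$. Hence all nodes have $r\ge h^{K'}$ with $K'=K'(K,Q)$, and there are $O(\log(1/h))$ generations.

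Passing to a piece does not increase $b$. So Proposition \ref{p:flux}(1) and bounded overlap give, for the nodes of each fixed radius $r$,
\begin{equation}\label{e:gen}
\sum\beta r^{n-1}\ls hr^{-\delta},\qquad\sum r^n\ls r^{-\delta},\qquad\sum\int_W|\nabla y|^2\ls\kappa^2r^{-\delta}.
\end{equation}
We now estimate the part of $\Def$ in each stopped node over its core.

\emph{Case (a).} Since $b\ls h/r+\kappa r$, we have $r\ls h^{1-\delta}$. Let $z\in\Def$ lie in $W$ over the core, so that $\spt W\subset B_{3r}(z)$. We claim that $\Theta(p,20r)\le Q-h^{4\delta}$ for all $p\in B_{6r}(z)$.

If not, $\Theta(p,\cdot)$ varies by at most $h^{4\delta}$ on $[20r,\rho]$. For vertical unit vectors $e$ we have $\|e\|_{p,\rho/4}\ls(\kappa+r)/\rho\ls h^{1/2}$. Lemma \ref{l:drift}, applied on $O(\log(1/h))$ dyadic scales, gives $\|e\|_{p,20r}\ls h^{2\delta}\log(1/h)$. Then $b\ls h^{2\delta}\log(1/h)+\kappa$, which contradicts $b\ge h^\delta$.

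By Lemma \ref{l:descent}, the node contributes $\ls h^{-4\delta C_1}r^{n-1}$. By \eqref{e:gen}, these nodes together contribute $\ls h^{1-(1+K'+4C_1)\delta}\log(1/h)$.

\emph{Case (b).} Let $\ell$ be the affine map realizing $s$ in each component, and put $\xi=\kappa+|\partial\ell|$. This is small because $W$ is almost horizontal. Apply \eqref{e:sup} to $v-\ell$. It bounds the supremum of $|v-\ell|$, and its gradient term gives
\[
\xi\ls_\gamma\beta+\kappa+\Big(r^{-n}\int_W|\nabla y|^2\Big)^{1/2}.
\]
Lemma \ref{l:recenter} gives a $(\kappa',h')$-slab of multiplicity less than $Q$ that covers $W$ over the core, with
\[
h^{K'+1}\le h'\ls_\gamma\beta+\kappa\xi r,\qquad\kappa'\ls h'+\kappa r .
\]
By \eqref{e:gen} and $\kappa^2\le h$, at each radius we have $\sum h'r^{n-1}\ls_\gamma hr^{-\delta}$ and $\sum\kappa'r^{n-1}\ls_\gamma\kappa r^{-\delta}$. Apply Theorem \ref{t:slab} with exponent $1-\delta$, and then the Cauchy--Schwarz inequality. These nodes contribute at most
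\[
C_\delta\,h^{-(2K'+1)\delta}(h\kappa)^{1/2}\log(1/h).
\]

\emph{Case (c).} The points of these nodes over their cores have $\Theta(z,h^K)\ge Q-\frac14$. Cover $\Def$ by $C\rho^{-n-k}$ balls $B_{\rho/2}(z)$ with $z\in\Def$. The second estimate of Lemma \ref{l:descent}, with $d=h^3$, bounds the contribution by
\[
C\rho^{-n-k}h^{-3C_1}(h^K/\rho)^{1/2}\le h.
\]

For small $\delta$ and $\kappa$, the three contributions sum to at most $(h\kappa)^{\alpha/2}$.
\end{proof}

The next proof uses a blow-up in which energy may concentrate. Measure-valued blow-ups of this kind appear in \cite{HS,O2}. In \cite{O1,O2} the difference between mass and tilt, our $\sigma$, is controlled by a one-sided inequality. We use the bound \eqref{e:defect} instead.

\begin{proof}[Proof of Theorem \ref{t:cover}]
Take any sequence of slabs of multiplicity $Q$ with $\kappa\to0$. It suffices to construct the covering along a subsequence, with some fixed $c_0$. We omit the index and assume $\kappa/h\to K\in[1,\infty]$.

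\emph{Step 1: Centering.} Let $\Phi$ be the fundamental solution of $\Delta_0$, and let $\chi\in C_c^\infty(D_7)$ equal $1$ on $D_6$. Define
\[
\bar g(x)=-Q^{-1}\int y\,[\Delta_0,\chi]\Phi(\cdot-x)\,d\mu .
\]
This function is harmonic on $D_6$ and is $O(\kappa)$ in $C^3(D_5)$. Let $\psi\in C_c^1(D_5)$. The identity $\int y\,\Delta(\chi\,\Phi*\psi)=0$ gives $\int\psi y\,d\mu=Q\int\psi\bar g\,dx+O(\kappa^3\|\psi\|_{C^1})$. By \eqref{e:sigma}, $\pi_\#\mu-Q\,dx$ has mass $O(\kappa^2)$ on $D_5$. So $v=y-\bar g$ satisfies
\begin{equation}\label{e:center}
\int\psi v=O(\kappa^3\|\psi\|_{C^1}),\qquad\int\nabla v\cdot Y=O(\kappa^3\|Y\|_{C^2}).
\end{equation}
Here $Y(x)$ is a horizontal field supported in $D_5$, and the second estimate follows from the first by stationarity. Testing with radial mollifiers gives $|\bar g-g|\ls h$ on $D_4$. We replace $g$ by $\bar g$. Then $|v|\ls h$ in $\bC_4$, and $\int_{\bC_3}|\nabla v|^2\ls h^2$ by \eqref{e:sup}.

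\emph{Step 2: Expansion of the density.} Let $p=(x,y_0)$ with $x\in D_2$ and $|y_0|\le2\kappa$, and let $\rho\le r\le1/4$. Write $X=\pi(z)-x$, and from now on evaluate $\phi,\phi'$ at $|X|^2/r^2$. Define the Weiss-type energies \cite{We}
\begin{align*}
h^2R(x,r)&=r^{-n}\int\phi\,d\sigma+r^{-n}\int\big(\tfrac12\phi|\nabla v|^2+r^{-2}\phi'|v|^2\big)d\mu,\\
\cW(r)&=r^{-n}\int_{\RR^n}\big(\tfrac12\phi|\partial g|^2+r^{-2}\phi'|g-y_0|^2\big)dX .
\end{align*}
Expanding $g-y_0$ in homogeneous harmonic polynomials shows that $\cW(r)\le C\kappa^2r^2$, and that
\[
r\partial_r\cW=2r^{-n-2}\int_{\RR^n}|\phi'||\zeta|^2dX,\qquad\zeta=g-y_0-X\cdot\partial g .
\]
Now expand the kernel of $\Theta$ to first order in $|y-y_0|^2$, and substitute $y=g+v$. The mixed terms are controlled by \eqref{e:center}, and we obtain
\begin{equation}\label{e:expand}
\Theta(p,r)-Q=h^2R(x,r)+Q\cW(r)+O(\kappa^4r^{-n-4}).
\end{equation}
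The vertical part of $(z-p)^\perp$ is $\zeta+\zeta'$, where $\zeta'=v-X\cdot\nabla v+O(\kappa|\nabla y|^2)$. Insert this in \eqref{e:mono}. By \eqref{e:center} again,
\begin{equation}\label{e:almost}
r\partial_r(\Theta-Q\cW)\ge2r^{-n-2}\int|\phi'||\zeta'|^2-C\kappa^4r^{-n-4}.
\end{equation}
Both $\kappa^4\rho^{-n-4}=\kappa^3$ and $\kappa^2\rho^2$ are $o(h^2)$. Hence
\begin{equation}\label{e:deficit}
\Theta(p,\rho)-Q\le h^2\big(R(x,r)+o(1)\big).
\end{equation}
Projecting $p$ onto $\{|y|\le2\kappa\}$ can only increase $\Theta$. So our upper bounds for $\Theta$ hold for all $y_0$.

\emph{Step 3: The limit.} We have $\int_{\bC_3}|\Delta v|\ls\kappa^3=o(h)$. Apply Lemma \ref{l:sheets} on $D_3$ to each component $f$ of $v/h$, and collect all $kQ$ sheets into a vector $u$. By \eqref{e:center}, the sheets of each component sum to zero. So the partial sums $U_i$ are nonnegative, bounded and subharmonic, and in particular lie in $W^{1,2}_{loc}$. We use their upper semicontinuous representatives. Let $w$ be the sum of all of them, and put $\nu=\Delta_0w$. Then $w\approx|u|$ and $\nu(D_2)\ls1$.

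Let $\cE$ and $\sigma_\infty$ be weak limits of $h^{-2}\pi_\#(|\nabla v|^2\mu)$ and $h^{-2}\sigma$. The formula for $\Delta|v|^2$ gives $\cE=\frac12\Delta_0|u|^2$. In each component, $\sum u_i\Delta_0u_i=\sum_{i<Q}(u_i-u_{i+1})\Delta_0U_i$. So the product rule gives
\[
0\le\cE-|\partial u|^2dx\le2w\,\nu .
\]
For a test field $Y(x,t)$, stationarity applied to $\int_0^fY(x,t)\,dt$ gives
\[
\int Y(x,f)\cdot\nabla f\,d\mu\to\sum_i\int Y(x,u_i)\cdot\partial u_i\,dx .
\]
The set $\{|\nabla v|>h^{1/2}\}$ contributes only $O(h^{1/2})$ to the left side. Also $\partial u_i=\partial u_{i'}$ almost everywhere on $\{u_i=u_{i'}\}$. By duality, the limit of the normalized energy on $\{|\nabla v|\le h^{1/2}\}$ is at least $|\partial u|^2dx$. Since $|\nabla y|^4\ls\kappa^4+|\nabla v|^4$, estimate \eqref{e:sigma} yields
\begin{equation}\label{e:defect}
|\sigma_\infty|(D_r(x))\ls\min\Big\{\cE(D_{3r}(x)),\ \int_{D_{3r}(x)}w\,d\nu\Big\}.
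\end{equation}

Put $H(x,r)=r^{-n-2}\int|\phi'||u|^2dX$. Using $\cE=\frac12\Delta_0|u|^2$ and integrating by parts, we see that $R$ converges locally uniformly to
\[
R_\infty=\tfrac12r\partial_rH+r^{-n}\int\phi\,d\sigma_\infty .
\]
By the same duality, \eqref{e:expand} and \eqref{e:almost} give, as distributions in $r$,
\begin{equation}\label{e:weiss}
r\partial_rR_\infty\ge2r^{-n-2}\int|\phi'||u-X\cdot\partial u|^2dX .
\end{equation}

\emph{Step 4: Points of full density.} Define the compact set
\[
Z=\{x\in\bar D_1:R_\infty(x,r)\ge0\text{ for all }r\le1/4\}.
\]
By \eqref{e:deficit}, each point of $\bar D_1\setminus Z$ has a neighborhood over which $\spt V\cap\bC_1$ eventually lies in $\Def$.

Let $x\in Z$, and center all discs at $x$. By $R_\infty\ge0$ and \eqref{e:defect},
\[
\fint_{D_{r/2}}|u|^2\ls r^{2-n}\cE(D_{3r})\ls\fint_{D_{6r}}|u|^2-\fint_{D_{r/2}}|u|^2 .
\]
Iterating, and using that $w\approx|u|$ is subharmonic, we get
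\begin{equation}\label{e:decay}
\fint_{D_t}w\ls(t/r)^c\fint_{D_r}w\qquad(t\le r).
\end{equation}
In particular $w(x)=0$. Put $a(x,r)=r^{-1}\fint_{D_r}w$. By \eqref{e:decay}, the average of $w$ halves over a fixed ratio of radii. Green's formula then gives
\begin{equation}\label{e:a}
a(x,r)\ls r^{1-n}\nu(D_r(x))\ls a(x,2r)\qquad(x\in Z).
\end{equation}

The restriction of $\nu$ to $Z$ is singular with respect to Lebesgue measure. Otherwise there is a Lebesgue density point $x$ of $Z$ with $\nu(D_r(x))\approx r^n$, and so $a(x,r)\approx r$. But every point of $D_r(x)$ is within $o(r)$ of $Z$. Then \eqref{e:decay} gives $\sup_{D_r(x)}w=o(r^2)$, a contradiction.

\emph{Step 5: Almost every point has a book scale.} In this step $K<\infty$. Call $r<1/(8\Gamma)$ a \emph{book scale} at $x\in Z$ if
\begin{equation}\label{e:bookscale}
a(x,4\Gamma r)<2a(x,r/2),\qquad\max_{\bar D_{2r}(x)}R_\infty(\cdot,\Gamma r)+K^2r^2<c\,\eps_\eta\,a(x,r)^2 .
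\end{equation}
Let $Z_0$ be the closed set of points of $Z$ with no book scale. We claim that $\nu(Z_0)=0$.

By a \emph{tangent} we mean a nonzero $L^2_{loc}(\RR^n)$ limit $\tilde u$ of locally bounded rescalings $u(x_j+r_j\cdot)/c_j$, with associated $\tilde w,\tilde\nu,\tilde H$, such that:
\begin{itemize}
\item $r_j\to0$ and $c_j/r_j^2\to\infty$;
\item the measures $c_j^{-2}r_j^{2-n}|\sigma_\infty|(x_j+r_j\cdot)$ tend to zero locally;
\item every point of $\spt\tilde\nu$ is a limit of points of $(Z_0-x_j)/r_j$.
\end{itemize}

Suppose $\nu(Z_0)>0$. By Step 4, there is a $\nu$-density point $x\in Z_0$ with $r^{-n}\nu(D_r(x))\to\infty$. Choose $r_j\to0$ such that $\nu(D_{Tr_j}(x))\le2T^{n+1}\nu(D_{r_j}(x))$ for $1\le T\le1/r_j$, and put $c_j=r_ja(x,r_j)$. By \eqref{e:a}, the rescaled partial sums are locally bounded. Being subharmonic, they subconverge, and the limit is nonzero. The rescalings of $\nu$ restricted to the complement of $Z_0$ tend to zero. Since $w=0$ on $Z_0$, \eqref{e:defect} shows that the limit is a tangent.

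For any tangent, the rescalings of $R_\infty$ converge to $\frac12r\partial_r\tilde H$. So this function satisfies \eqref{e:weiss}, and it is nonnegative at centers in $\spt\tilde\nu$. In particular $\tilde w=0$ on $\spt\tilde\nu$. Moreover,
\[
r\partial_r\tilde H=2r^{-n-2}\int|\phi'|\,\tilde u\cdot(X\cdot\partial\tilde u-\tilde u)\,dX .
\]
The Cauchy--Schwarz inequality gives $(r\partial_r\tilde H)^2\le\tilde H\,(r\partial_r)^2\tilde H$. Thus $\tilde H>0$, and $\log\tilde H$ is convex in $\log r$. This is Almgren's frequency monotonicity \cite{Alm}.

At a point of $\spt\tilde\nu$, the slope of $\log\tilde H$ has a limit $2\beta\ge0$ as $r\to0$. A normalized blow-up there is again a tangent, by a diagonal argument, and it has $\tilde H(0,r)=r^{2\beta}$. By the equality case, it is homogeneous of degree $1+\beta$.

We now use Federer's dimension reduction \cite{Fe}. Among homogeneous tangents of degree at least one, take one whose subspace of translation invariance has maximal dimension. Since $\tilde w\ge0$ vanishes at $0$ and is not identically zero, $\tilde\nu\ne0$. The Riesz measure of a locally bounded subharmonic function does not charge subspaces of dimension at most $n-2$. Blowing up at a point of $\spt\tilde\nu$ outside the invariant subspace would add an invariant direction. So the subspace has dimension $n-1$, and $\tilde u$ is a function of one variable.

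As $\tilde w$ is harmonic where it is positive, the degree is one. So the function $a(0,\cdot)$ of $\tilde u$ is a positive constant. At every center, $\frac12r\partial_r\tilde H$ is nondecreasing and tends to $0$ as $r\to\infty$, so it is nonpositive. Since $0\in\spt\tilde\nu$, we may take $x_j\in Z_0$. Then $r_j$ is a book scale at $x_j$ for large $j$. This contradiction proves the claim.

\emph{Step 6: The covering.} Let $r$ be a book scale at $x$, and put $p=(x,g(x))$. The ball $B_r(p)$ eventually contains the support over $D_{r/2}(x)$. We check that it satisfies the hypotheses of Theorem \ref{t:book} with
\[
\theta=c\,h\,a(x,r),\qquad\bar\theta=C\,h\,a(x,r/2).
\]
The density bound follows from \eqref{e:expand} and \eqref{e:bookscale}. The height bound follows from \eqref{e:sup} and \eqref{e:bookscale}, which includes $Kr\le a(x,r)$. The lower bound on the distance from planes holds because in each component $\sum u_i=0$, so that $\sum|u_i-t|^2\ge\sum|u_i|^2$ for all $t$.

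By \eqref{e:a}, $\bar\theta r^{n-1}\ls h\,\nu(D_{r/2}(x))$. So if $K<\infty$, Besicovitch's theorem covers $Z\setminus Z_0$ by such discs $D_{r/2}(x)$, with the sum required in (2).

At each $x\in Z$, either $\nu(D_{4\Gamma r}(x))\le(4\Gamma)^{n+2}\nu(D_r(x))$ for arbitrarily small $r$, or $\nu(D_r(x))=O(r^{n+2})$. In both cases, \eqref{e:a} gives arbitrarily small $r$ with
\[
a(x,4\Gamma r)\ls r^{1-n}\nu(D_r(x))+r^2 .
\]
On such a disc $D_i$, of radius $r_i$, estimate \eqref{e:sup} and Lemma \ref{l:recenter} eventually give a slab with
\[
h_i\approx h\big(r_i^{1-n}\nu(D_i)+r_i^{1+\iota}\big),\qquad\kappa_i\approx h_i+\kappa r_i .
\]
For a family of these discs with bounded overlap, the Cauchy--Schwarz inequality gives
\[
\frac{\sum(h_i\kappa_i)^{1/2}r_i^{n-1}}{(h\kappa)^{1/2}}\ls\Big(\frac h\kappa\Big)^{1/2}\sum\nu(D_i)+\Big(\sum\nu(D_i)\sum r_i^n\Big)^{1/2}+\sup r_i^{\iota/2}.
\]
If $K<\infty$, cover $Z_0$ by such a family inside an open set of small $\nu$-measure. If $K=\infty$, Step 4 splits $Z$ into a $\nu$-null set and a Lebesgue-null set. Cover each inside an open set on which the corresponding measure is small. In both cases the right side can be made as small as we wish.

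Together with the neighborhoods from Step 4, these discs form an open cover of $\bar D_1$. A finite subcover gives the required covering for all late terms of the subsequence, and determines $c_0$.
\end{proof}

\section{Proof of the Main Theorems}

\begin{proof}[Proof of Theorems \ref{t:main}, \ref{t:flat} and \ref{t:slab}]
We prove $(S_\lambda)$ by induction on $\lambda\in\hZ$. The statement $(S_{1/2})$ holds because a varifold of density less than $1$ is zero. Assume $(S_{\lambda-1/2})$. By Lemma \ref{l:descent}, $G(\lambda')<\infty$ for all $\lambda'<\lambda$.

For $s>0$, let $\Sigma_s$ be the set of $z\in\spt V$ such that all points of $\spt V\cap B_s(z)$ are regular and have $|A|\le1/s$. These sets increase to $\reg V$ as $s\to0$. Passing to a piece and dilating by a factor of at least $2$ maps $\Sigma_s$ into $\Sigma_{2s}$. For $d\in(0,\frac14)$ and $\alpha\in(\frac12,1)$, put
\[
G_s=\sup\int_{B_1\cap\Sigma_s}|A|,\qquad F_s=\sup\ (h\kappa)^{-\alpha/2}\int_{\bC_1\cap\Sigma_s}|A-\partial^2g| .
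\]
The suprema are over varifolds in $B_2$ and over slabs, in both cases of density at most $\lambda+d$. Below, $C_*$ denotes constants that may depend on every parameter except $s$.

For $s\ge100$ we have $G_s+F_s\ls1$. Only the case of a slab with small $\kappa$ needs comment. If $\Sigma_s\neq\emptyset$, the slab is smooth with $|A|\le1/100$. Over $D_4$ it is then a union of minimal graphs $f$ with $\|f\|_{C^3}\ls\kappa$. So $\|\Delta_0(f-g)\|_{C^1}\ls\kappa^3$, and $|A-\partial^2g|\ls h+\kappa^2\ls h$ over $D_1$.

\emph{Step 1: Slabs.} We claim that for every $\alpha$ close enough to $1$ there is $M\ge1$, independent of $d$ and $s$, such that
\begin{equation}\label{e:F}
F_s\le C_*+\max\{\tfrac12F_{2s},\,MG_s\}.
\end{equation}
Fix a small $\eta$, and let $c_0$ be given by Theorem \ref{t:cover}. Take $\alpha$ with $c_0^{\alpha-1}\le2$, and then a small $\kappa_0$. A slab with $\kappa\ge\kappa_0$ is covered by unit balls, and contributes at most $C\kappa_0^{-2}(G_s+1)$. A slab with $\kappa<\kappa_0$ and multiplicity less than $\lambda$ is handled by $(S_{\lambda-1/2})$. In the remaining case the multiplicity is $Q=\lambda$, and we apply Theorem \ref{t:cover}.

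The deficient set is handled by Theorem \ref{t:def}. The cylinders contribute at most
\[
C(F_{2s}+1)\sum(h_i\kappa_i)^{\alpha/2}r_i^{n-1}\le C\eta\,(F_{2s}+1)(h\kappa)^{\alpha/2}.
\]
Rescale one of the balls and apply Theorem \ref{t:book}. We divide the resulting balls into three groups.
\begin{itemize}
\item The family $\cR$ contributes $\ls\eta\bar\theta^\alpha F_{2s}$ to $\int|A|$.
\item The balls of $\cD$ with $t_B\le\bar\theta^{2n}$ split into flat pieces, since $\bar\theta^{2n}\le c_\eta\theta$ for small $\kappa_0$. Summing over dyadic values of $t_B$, they contribute at most $C_\eta\bar\theta^{2\alpha}F_{2s}$. (If $t_B=0$, the pieces are planar.)
\item The other balls of $\cD$ have $\sum r_B^{n-1}\le C_\eta\log(1/\bar\theta)$. They are covered by $(C_\eta\bar\theta,C_\eta\bar\theta)$-slabs of density at most $Q-\eps_\eta\theta^2$. These slabs are entirely deficient, because $(C_\eta\bar\theta)^3\le\eps_\eta\theta^2$. Theorem \ref{t:def}, with exponent $(1+\alpha)/2$, bounds their total contribution by $\bar\theta^\alpha$.
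\end{itemize}
So for small $\kappa_0$ the rescaled ball contributes at most $(C\eta F_{2s}+1)\bar\theta^\alpha$. Moreover,
\[
\sum\bar\theta_i^\alpha r_i^{n-1}\ls(c_0\kappa)^{\alpha-1}h\le2(h\kappa)^{\alpha/2}.
\]
When balls occur, $|\partial^2g|\ls\kappa\le h/c_0$. The change of $g$ costs $O(h)$. Since the constants multiplying $\eta$ do not depend on $\eta$, \eqref{e:F} follows once $\eta$ is small.

\emph{Step 2: Balls.} We claim that for some $d>0$,
\begin{equation}\label{e:G}
G_s\le C_*+\tfrac12G_{2s}+\tfrac1{4M}F_{2s}.
\end{equation}
Cover $B_1$ by $C$ balls of radius $1/(4\Gamma)$, and rescale each to unit size. Choose small numbers $\eta$, $\theta$ and $t\le c_\eta\theta$, and put $d=\eps_\eta\theta^2$.

If $\int_{B_3}\dist(z,S)^2<\theta^2$ for some $n$-plane $S$, then $V$ is $C\theta$-flat on the ball by (F4). The ball contributes $\ls\theta^\alpha F_{2s}$. Otherwise Theorem \ref{t:book} applies with $\bar\theta=2\Gamma$. Separating the balls of $\cD$ with $t_B\le t$ from the others bounds the contribution by
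\[
\eta G_{2s}+C_\eta t^{\alpha/n}F_{2s}+C_\eta\log(1/t)\,G(\lambda-d).
\]
Choosing $\eta$, then $\theta$, and then $t$ small proves \eqref{e:G}.

\emph{Step 3: Conclusion.} By \eqref{e:F} and \eqref{e:G}, the quantity $X_s=\max\{F_s,MG_s\}$ satisfies
\[
X_s\le C_*+\tfrac34X_{2s}.
\]
It is bounded for $s\ge100$, and hence for all $s>0$. Let $s\to0$. We obtain $G(\lambda+d)<\infty$, and the estimate of Theorem \ref{t:slab} for slabs of density at most $\lambda+d$.

By (F1) and monotonicity, a slab of multiplicity at most $\lambda$ with $\kappa$ small has density at most $\lambda+d$ in $\bC_7$. Lemma \ref{l:recenter}, with $r=1/10$ and $\ell=0$, therefore removes the density restriction. This proves the estimate for all $\alpha$ close to $1$, and so for all $\alpha\in(0,1)$. Thus $(S_\lambda)$ holds for every $\lambda$, and Theorem \ref{t:slab} follows.

Finally, a varifold with $\|V\|(B_2)\le\Lambda$ has density at most $C(n)\Lambda$ in $B_{3/2}$. Cover $B_1$ by balls of radius $1/4$. Theorem \ref{t:main} follows from the finiteness of $G$. Theorem \ref{t:flat} follows from Theorem \ref{t:slab} when $h$ is small, and from Theorem \ref{t:main} otherwise.
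\end{proof}

\end{document}
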